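\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\def\pw{\mathrm{pw}}
\def\peak{\mathrm{peak}}
\parskip=\medskipamount

\title{Graph Searching with Few Configurations:\\ Pathwidth in Time $2^{O(k\log k)}n^{O(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Exact parameterized algorithms for pathwidth have long relied on typical sequences, which lead to a running time of $2^{O(k^2)}n$. Whether the quadratic exponent can be lowered is a well-known open problem. We give a deterministic algorithm that finds an optimal path decomposition in time $2^{O(k\log k)}n^{O(1)}$. It uses no typical sequences and works directly on the configurations of the search game. The main ingredient is a structure theorem: while well-organized searchers are busy in one part of the graph, there are only few places where they can wait in another part, and these places can be computed. The same running time follows for the node and edge search numbers and for the cutwidth of hypergraphs with edges of any size.
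\end{abstract}

\section{Introduction}

Pathwidth measures how closely a graph resembles a path. It governs the cost of dynamic programs that sweep over a graph, and it is one less than the number of searchers needed to catch an invisible fugitive~\cite{KP}. To exploit it, one first needs a path decomposition of small width.

Bodlaender and Kloks~\cite{BK} introduced \emph{typical sequences} for this task, and F\"urer~\cite{Furer} refined their method to an algorithm with running time $2^{O(k^2)}n$. This is the best published bound, and Bodlaender, Jaffke, and Telle~\cite{BJT} name its improvement as an open challenge. The same exponent appears for cutwidth~\cite{TSB,GPRTW}. Korhonen and Lokshtanov~\cite{KL} overcame typical sequences for treewidth, where they lowered the exponent from $O(k^3)$ to $O(k^2)$, but their local improvements do not preserve the shape of a path.

A second line of research explores the configurations of the search game. It includes Tamaki's algorithms~\cite{Tamaki11,Tamaki17} and the positive-instance driven framework of Bannach and Berndt~\cite{BB}, which lists only the configurations from which the searchers win. These methods perform well in experiments, but they are not fixed-parameter algorithms, as the number of winning configurations can be $n^{\Omega(k)}$ or more. We show that almost all of them can be ignored. Our contributions are as follows.

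\begin{description}
\item[Contribution I: A faster algorithm for pathwidth.]~\newline
Given an $n$-vertex graph and a number $k$, we deterministically find a path decomposition of width at most $k$, or report that none exists, in time $2^{O(k\log k)}n^{O(1)}$ (Theorem~\ref{thm:main}).

\item[Contribution II: A bound on the places where searchers wait.]~\newline
We organize the graph into a hierarchy of regions. In a suitably chosen strategy, the searchers that wait in a region are described by $O(k)$ choices, each among $(k\log n)^{O(1)}$ options (Theorem~\ref{thm:prune} and Lemma~\ref{lem:lists}).

\item[Contribution III: Further layout parameters.]~\newline
The running time carries over to the node search number, the edge search number, and the cutwidth of arbitrary hypergraphs (Corollary~\ref{cor:others}).
\end{description}

Several of our tools are known. Lemma~\ref{lem:commit} is the commitment principle of Tamaki~\cite{Tamaki11}, see also Nagamochi~\cite{Nagamochi}. Lemma~\ref{lem:linked} is a variant of the linkedness results of Thomas~\cite{Thomas} and Lagergren~\cite{Lagergren}. The idea of handling most components of a separator in one go appears in~\cite{SV,KKKTT,DOR}. The uncrossing in Lemma~\ref{lem:separate} extends the one for isolating cuts~\cite{DJPSY}, and its purpose resembles that of the cut covering lemma~\cite{KW}.

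\section{Graph Searching}

A \emph{configuration} of a graph $G=(V,E)$ is a map $X\colon V\to\{0,1,2\}$ such that no edge joins a vertex of value $0$ to one of value $2$. The three values are called \emph{contaminated}, \emph{occupied}, and \emph{clean}. A vertex set is \emph{touched} if it is not entirely contaminated. We write $S(X)$ for the set of occupied vertices, $f(X)=|S(X)|$ for the number of searchers, and $f_A(X)=|S(X)\cap A|$. A configuration without searchers in a connected set is constant on that set.

Configurations are ordered pointwise, and $[X,Y]$ denotes the set of those between $X$ and $Y$. They are closed under the pointwise minimum $\wedge$, the pointwise maximum $\vee$, and the \emph{mirror} operation $\bar X=2-X$.

A \emph{move} raises the value of one vertex by one. A \emph{strategy} from $X$ to $Y$ is a sequence of configurations $X=L_0,L_1,\dots,L_e=Y$ in which consecutive members differ by a move. When we construct strategies, we tacitly drop repetitions. \emph{Time} $t$ refers to $L_t$, and \emph{step} $t$ is the move from $L_{t-1}$ to $L_t$. The \emph{width} of the strategy is $\max_t f(L_t)$, and $\peak(X,Y)$ is the least width of a strategy from $X$ to $Y$. For $D\subseteq V$, let $h(D)$ be the peak in $G[D]$ from all-contaminated to all-clean. The sets $S(L_t)$ of such a strategy form a path decomposition, and $h(V)=\pw(G)+1$~\cite{KP}.

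Suppose that a connected set $D$ starts contaminated and ends clean. Its \emph{period} begins immediately before the first move on $D$ and ends immediately after the last one. In between, $D$ holds a searcher. Hence a step of a strategy of width $\ell$ lies in the periods of at most $\ell$ disjoint connected sets. If the period of $D$ contains no move on $N(D)$, then $N(D)$ is occupied throughout it.

\subsection{Dividing the Playing Field}

Until the proof of Theorem~\ref{thm:main}, we assume that a \emph{reference strategy} of width at most $b$ that cleans $G$ is given, and we set $K=4b$. Let $v_1,\dots,v_n$ be the order in which it occupies the vertices. Then
\begin{equation}\label{eq:order}
|N(\{v_{i+1},\dots,v_n\})|\le b\qquad\text{for all } i.
\end{equation}
Moreover, from any configuration $X$ of an induced subgraph we can clean that subgraph with $f(X)+b$ searchers, by joining $X$ with the reference strategy.

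\begin{lemma}\label{lem:regions}
In polynomial time one can compute, for every $u\in V$, a connected set $A_u\ni u$, called the \emph{region} with \emph{top} $u$, such that:
\begin{enumerate}
\item The components of $G$ and of $G[A_u]-u$ are regions. The latter are the \emph{children} of $A_u$.
\item Every connected set $D$ has a vertex $u$ with $D\subseteq A_u$. Regions that intersect or are adjacent are nested.
\item $|N(A_u)|\le 3b$, and every vertex lies in at most $d=b\lceil\log_2 n+2\rceil$ regions.
\end{enumerate}
\end{lemma}
\begin{proof}
In the reference strategy, each vertex $u$ is occupied during an interval of times within $\{1,\dots,2n-1\}$, and the intervals of adjacent vertices intersect. Let $s(u)$ be the time in this interval that is divisible by the largest power of two, say $2^{l(u)}$. Sort the vertices by non-increasing $l$. Let $A_u$ be the component of $u$ in the subgraph induced by $u$ and all later vertices. The first two items follow by considering the earliest vertex of the sets in question.

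Write $s=s(u)$ and $l=l(u)$. No interval of a vertex of $A_u$ contains $s\pm2^l$. By connectivity, all these intervals lie strictly between the two times. A vertex of $N(A_u)$ precedes $u$, so its interval contains a multiple of $2^l$. It is therefore occupied at time $s-2^l$, $s$, or $s+2^l$. Finally, $l$ and any one vertex of $A_u$ determine $s$, which leaves at most $b$ choices for $u$.
\end{proof}

We call $u$ an \emph{ancestor} of the vertices of $A_u$.

\subsection{Organizing the Searchers}

We add an isolated auxiliary vertex $v_0$, which counts as $g\ge0$ searchers while it is occupied.

\begin{definition}[Instance]
An \emph{instance on a region $R$} consists of an integer $0\le g\le K$ and configurations $X\le Y$ of $G[R]+v_0$. A strategy from $X$ to $Y$ is \emph{feasible} if its width is at most $K$.
\end{definition}

Vertices of $V\setminus R$ are regarded as permanently occupied, but are not counted. To break ties, give $v_0$ the weight $g$ and $v_i$ the weight $1+2^{-i}$ for $i\ge1$. Let $w(M)$ be the total weight of the counted searchers of $M$. Then $f=\lfloor w\rfloor$, and configurations of equal weight occupy the same vertices of $V$. We constantly use that
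\[
w(M\wedge M')+w(M\vee M')=w(M)+w(M'),
\]
and likewise for $f$. In particular, among the configurations that obey given upper and lower bounds there is a least lightest one. It can be found with a minimum cut computation~\cite{Picard}.

\begin{lemma}\label{lem:commit}
If $Z$ is lightest in $[X,Z]$, then $w(M\vee Z)\le w(M)$ for all $M\ge X$. If $Z$ is lightest in $[Z,Y]$, then $w(M\wedge Z)\le w(M)$ for all $M\le Y$. If $Z$ is lightest in $[X,Y]$, then $\peak(X,Z)$ and $\peak(Z,Y)$ are at most $\peak(X,Y)$.
\end{lemma}
\begin{proof}
In the first case $w(M\wedge Z)\ge w(Z)$, and in the second $w(M\vee Z)\ge w(Z)$. For the last statement, apply these to all configurations of a strategy.
\end{proof}

The \emph{cost} of step $t$ is $w(L_{t-1})+w(L_t)$, and the cost of a vertex is the total cost of the steps on it. A feasible strategy is \emph{optimal} if the sequence of costs of $v_0,v_1,\dots,v_n$ is lexicographically smallest. Mirroring an optimal strategy and reading it backwards gives an optimal strategy of the mirrored instance. We refer to this as \emph{time reversal}.

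A connected set $A\subseteq R$ is \emph{active} if it is contaminated in $X$ and clean in $Y$. Let $U_i=R\cap\{v_{i+1},\dots,v_n\}$. If step $t$ is on $v_i$, we say that $A$ is \emph{below} $t$ if it is active and contained in $U_i$. In the next three lemmas, $L$ is an optimal strategy.

\begin{lemma}\label{lem:linked}
For $s\le t$, one of $L_s,\dots,L_t$ is lightest in $[L_s,L_t]$.
\end{lemma}
\begin{proof}
Suppose not, and let $Z$ be lightest. Replace this part of the strategy by the sequence of the $L_\sigma\wedge Z$ followed by the sequence of the $L_\sigma\vee Z$. By Lemma~\ref{lem:commit}, neither the width nor the cost of any move increases. The first move that led to a configuration not bounded by $Z$ now starts from $Z$, so it becomes cheaper.
\end{proof}

\begin{lemma}\label{lem:delay}
Let $A$ be below step $t$, let $\tau\ge t$, and let $C\le L_\tau$ agree with $L_\tau$ outside $A$. If $\peak(C,L_\tau)\le K$ and $w(L_\sigma\wedge C)\le w(L_\sigma)$ for all $\sigma\le\tau$, then $w(L_t\wedge C)=w(L_t)$.
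\end{lemma}
\begin{proof}
Follow $L_\sigma\wedge C$ for $\sigma\le\tau$, go from $C$ to $L_\tau$, and continue as before. This strategy is feasible, and no move outside $A$ becomes more expensive. By optimality, the move of step $t$ cannot become cheaper.
\end{proof}

If $D$ is active and $N(D)$ is occupied at time $\tau$, we may \emph{relocate} $D$ to $\tau$. That is, we delete all moves on $D$ and clean $G[D]$ at time $\tau$ in one go. No move outside $D$ becomes more expensive, and those in the old period of $D$ become cheaper.

\begin{lemma}\label{lem:siblings}
Let $|W|\le2K$, and let $\mathcal D$ be a family of disjoint active regions $D$ with $\emptyset\ne N(D)\subseteq W$. For all $x,y\in W$, possibly equal, select among the members adjacent to both the $4K^2+1$ with the largest values of $h$, or all if there are fewer. If $D\in\mathcal D$ is below some step of its own period, then $D$ is selected.
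\end{lemma}
\begin{proof}
Suppose not. Let $x$ be the vertex of $N(D)$ that is touched last, and let $y$ be the one that stays unclean for the shortest time. The at most $4K$ moves on $W$ meet at most $4K^2$ periods. So some $D'$ selected for $x,y$ has no such move in its period. During this period $x$ and $y$ are occupied, and hence so is all of $N(D)$.

At some time $D'$ holds at least $h(D')\ge h(D)$ searchers. Making $D'$ contaminated in that configuration leaves at most $K-h(D)$ searchers. By Lemma~\ref{lem:linked}, we have $f(L_\tau)\le K-h(D)$ at some time $\tau$ in the period of $D'$. Relocating $D$ to $\tau$ contradicts optimality.
\end{proof}

To \emph{solve} an instance means to find a feasible strategy in which the cost of $v_0$ is minimum, or to report that none exists. By keeping $v_0$ occupied and varying $g$, we can thereby compute any peak in $G[R]$ that is at most $K$. By letting $v_0$ move, we obtain a second operation.

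\begin{lemma}\label{lem:closure}
Let $H$ be a configuration of $G[R]$ with $f(H)\le3b$, and let $0\le r\le b$. Call $D\ge H$ \emph{reachable} if $\peak(H,D)\le f(H)+r$. Among the lightest reachable configurations there is a greatest one, the \emph{$r$-closure} of $H$. It lies above every reachable $D$ that is lightest in $[H,D]$, and it can be computed by solving $O(n)$ instances on $R$.
\end{lemma}
\begin{proof}
Let $D^*$ be a lightest reachable configuration. By Lemma~\ref{lem:commit} it is lightest in $[H,D^*]$. For the same reason, $\peak(D^*,D^*\vee D)\le f(H)+r$ for every reachable $D$, and $w(D^*\vee D)\le w(D^*)$ if $D$ is lightest in $[H,D]$. This proves the first two assertions.

Now set $g=K-f(H)-r$, start from $H$ with $v_0$ occupied, and ask for everything to be cleaned. From $D^*$ we can finish with $4b$ searchers. Thus a solution moves $v_0$ at a lightest reachable configuration. The closure has the same searchers. We obtain it by testing, for each contaminated component, whether it can be cleaned from there within the bound $f(H)+r$.
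\end{proof}

\section{Where Searchers Wait}

During a step, the searchers in the regions below it are waiting. We now study the case that all searchers of a region are gathered in a smaller region. For a configuration $Z$, let $\lambda_Z(A)$ be the minimum of $f_A$ over all configurations that agree with $Z$ outside $A$.

\begin{definition}[Candidate]
A \emph{candidate} for a region $A$ is a pair $(B,Z)$, where $B\subsetneq A$ is a region and $Z$ is a configuration of $G[N[A]]$ with
\[
1\le f_B(Z)=f_A(Z)\le K\qquad\text{and}\qquad\lambda_Z(B)=\lambda_Z(A).
\]
It is \emph{realized} by an optimal strategy $L$ of some instance and a step $t$ if $A$ is below $t$ and $L_t=Z$ on $A$.
\end{definition}

If $\lambda_Z(A)\ge1$, we call the candidate a \emph{front}. Otherwise $Z$ can be changed within $B$ so that it becomes constant on $A$. Then $A\setminus B$ is contaminated or clean, and we speak of an \emph{island} or a \emph{lake}, respectively.

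\begin{theorem}\label{thm:prune}
There is a number $\nu=(Kd)^{O(1)}$ with the following property. Given $\nu$ candidates $(A_j,Z_j)$ for $A$ with pairwise disjoint $A_j$, one can find one that is not realized. This takes time $2^{O(K)}n^{O(1)}$, plus the time to solve that many instances on regions contained in $A$.
\end{theorem}

A third of the candidates have the same type, and time reversal exchanges lakes and islands. So it suffices to treat islands (Lemma~\ref{lem:islands}) and fronts (Lemma~\ref{lem:fronts}). The idea is the same in both cases. A strategy that realizes one candidate must later deal with the regions of all the others. When it does so, it has spare searchers, and the work on an easy candidate could have been postponed until then.

\subsection{Abandoning Islands}

Fix $q^4$ islands $(A_j,Z_j)$ with disjoint $A_j$, where $q=cK^3d$ for a sufficiently large integer constant $c$. Let $S_j=S(Z_j)\cap A$.

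An island may grow before spare searchers become available, so we first bound this growth. Let $J$ be a set of indices, $j\in J$, and $Q\subseteq N(A)$. Let $\mathcal C(J,j,Q)$ consist of the configurations $Y$ of $G[N[A]]$ such that
\begin{itemize}
\item $Q$ is clean and $N(A)\setminus Q$ is occupied,
\item $Y\ge Z_j$ on $A$, and
\item no vertex of any $S_i$ with $i\in J\setminus\{j\}$ is clean.
\end{itemize}
If this class is nonempty and its least lightest member has at most $K$ searchers in $A$, we call that member a \emph{$J$-expansion} of $j$.

\begin{lemma}\label{lem:separate}
Let $|J|\ge q^4/2$, and let $Y_j$ be a $J$-expansion of $j$ for each $j\in J$. One can delete $O(K^2dq^3)$ indices and find, for each remaining $j$, a region $B_j$ and a connected set $F_j$ with $A_j\subseteq F_j\subseteq B_j\subseteq A$ such that:
\begin{enumerate}
\item No vertex of $N(B_j)$ is clean in $Y_j$.
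\item $F_j\setminus A_j$ is the set of vertices of $B_j\setminus A_j$ that are clean in $Y_j$.
\item Every vertex lies in at most three of the sets $F_i$.
\item Every vertex of $N(B_j)$ with a neighbor in $F_j$ has neighbors in more than $3K+1$ of the sets $F_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
As long as some vertex of $N(A)$ is clean in at least one but fewer than $q^3$ of the $Y_j$, delete these indices. This removes at most $Kq^3$ of them. For the indices that remain at this point, let $a(v)$ and $o(v)$ count the $Y_j$ in which $v$ is clean and occupied, respectively. Let $T_\rho(v)$ be the $\rho$-th largest of the values $Y_j(v)$. Then $T_\rho$ is a configuration, it occupies $v$ exactly if $a(v)<\rho\le a(v)+o(v)$, and $\sum_\rho f_A(T_\rho)\le Kq^4$. Let $n_\rho$ be the number of $v\in A$ with $T_\rho(v)=1$ and $a(v)\ge1$, and let $\Sigma_\beta=\sum_{\rho=3}^\beta n_\rho$.

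\begin{claim}
$\Sigma_\beta\le\beta Kq$ for $3\le\beta\le q^3$.
\end{claim}
\begin{proof}
For $4\le\beta\le q^3$, consider the configurations
\[
Y_j'=Y_j\wedge\Bigl(T_\beta\vee\bigwedge_{i\ne j}\bar Y_i\Bigr).
\]
They agree with $Y_j$ wherever $a=0$ or $a\ge\beta$, and in particular on $N(A)$. They are also nonzero on $S_j$. So joining $Y_j'$ with $Z_j$ on $A$ adds no searcher and gives a member of the class that defines $Y_j$. Hence $f_A(Y_j')\ge f_A(Y_j)$.

Consider $v\in A$ with $1\le a<\beta$, and let $\gamma$ be its contribution to $\Sigma_{\beta-1}$. We compare how many of the $Y_j'$ and how many of the $Y_j$ occupy $v$. If $a+o\ge\beta$, then $v$ is counted in $n_\beta$, and the number grows by at most $a\le\beta-1-\gamma$. If $a+o<\beta$, the number drops by $o$ when $a\ge2$, and by $\max(o-1,0)$ when $a=1$. In both cases it drops by exactly $\gamma$.

Summing over $v$ gives $0\le(\beta-1)n_\beta-\Sigma_{\beta-1}$. Thus $\Sigma_\beta/\beta$ is non-decreasing, and at $\beta=q^3$ it is at most $Kq$.
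\end{proof}

By averaging, some $\rho$ with $q<\rho\le2q$ satisfies both $n_\rho\le6Kq$ and $f_A(T_\rho)\le3Kq^3$. Delete $j$ if $Y_j$ cleans a vertex that is occupied in $T_3$ or $T_\rho$. This removes at most $2n_3+\rho n_\rho=O(Kq^2)$ indices. For every other $j$, both $T_3$ and $T_\rho$ are constant on each component $F$ of the clean set of $Y_j$.

Suppose that $T_\rho=0$ on $F$. Then $F\subseteq A$. The set $F$ is touched in $Z_j$, since otherwise we could make it contaminated in $Y_j$ without changing the weight. So either $F\subseteq A_j$, or $F$ contains a vertex of $S_j$. Such a vertex has $a=1$, so in the second case $T_3=0$ on $F$. Let $F_j$ be the union of $A_j$ and all these components $F$. It is connected, and item~3 holds.

Let $W$ consist of $N(A)$ and the tops of all regions within $A$ that contain a searcher of $T_\rho$. Then $|W|\le4Kdq^3$. Delete the at most $3|W|$ indices with $F_j\cap W\ne\emptyset$. For the others, let $B_j$ be the component of $G[A]-W$ that contains $F_j$. It is a region, and $T_\rho$ is constant on it. The constant is $0$ because $S_j\subseteq B_j$. This gives item~2. A vertex of $N(B_j)\subseteq W$ is neither clean in $T_\rho$ nor contained in $F_j$, which gives item~1.

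Finally, as long as a vertex of $W$ has neighbors in at least one but at most $3K+1$ of the remaining sets $F_i$, delete these indices. This removes at most $(3K+1)|W|$ more and ensures item~4.
\end{proof}

\begin{lemma}\label{lem:islands}
Among the $q^4$ islands, one can find one that is not realized, within the bounds of Theorem~\ref{thm:prune}.
\end{lemma}
\begin{proof}
Let $Y$ be a $J$-expansion of $j$. Let $B$ be a region with $A_j\subseteq B\subseteq A$ such that no vertex of $N(B)$ is clean in $Y$. Then $f_B(Y)\le3b$, for otherwise we would save searchers by making $B$ contaminated, then cleaning $A_j$, and occupying its contaminated neighbors. Call $Y$ \emph{$r$-retractable} if, for some such $B$, the $r$-closure of $\bar Y|_B$ cleans a vertex of $S_j$. This can be tested by Lemma~\ref{lem:closure}.

We proceed in rounds $r=0,1,\dots,b$ and maintain a set $J$ with the following invariant.
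\begin{quote}
If $j\in J$ is realized by $(L,t)$, then there is a time $\tau\ge t$ such that $L_\tau$ is lightest in $[L_t,L_\tau]$, we have $f(L_\tau)\le K-r$, and no vertex of any $S_i$ with $i\in J\setminus\{j\}$ is clean in $L_\tau$.
\end{quote}
For $r=0$ it holds for the set of all indices, with $\tau=t$.

\begin{claim}\label{cl:false}
If all $J$-expansions of $j$ are $r$-retractable, then $j$ is not realized.
\end{claim}
\begin{proof}
Suppose otherwise, and take $L,t,\tau$ from the invariant. Let $Q$ be the clean part of $N(A)$ at time $\tau$. Occupying the rest of $N(A)$ turns $L_\tau$ into a member of $\mathcal C=\mathcal C(J,j,Q)$, so this class yields an expansion $Y$. Reversing the strategy to the closure gives configurations $M_0\le\dots\le M_e=Y$ that agree with $Y$ outside $A$ and satisfy $f(M_s)\le f(Y)+r$. Moreover, $w(M_0)\le w(Y)$, and some vertex of $S_j$ is contaminated in $M_0$.

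Let $M_s'$ be $M_s\wedge L_\tau$ on $A$ and $L_\tau$ elsewhere. On $N[A]$, the configuration $M_s\vee L_\tau$ belongs to $\mathcal C$, so it is not lighter than $Y$. Hence $f(M_s')\le f(L_\tau)+r\le K$, and neither $M_0'$ nor $M_e'$ is heavier than $L_\tau$. Since $M_e'\ge L_t$, it is lightest in $[L_t,L_\tau]$. By Lemma~\ref{lem:commit} we obtain $\peak(M_0',L_\tau)\le K$.

Let $C$ be the least lightest member of $[M_0',L_\tau]$. Lemmas~\ref{lem:commit} and~\ref{lem:delay} give $w(L_t\wedge C)=w(L_t)$. It follows that
\[
w(C)=w(L_t\vee C)\ge w(L_\tau)\ge w(M_0'),
\]
so $C=M_0'$. But then $L_t\wedge C$ lacks a searcher of $L_t$, and the two cannot have equal weight.
\end{proof}

If Claim~\ref{cl:false} applies to some $j\in J$, we are done. Otherwise, choose for each $j\in J$ an expansion $Y_j$ that is not $r$-retractable, and let $J'$ be the set left by Lemma~\ref{lem:separate}. Note that $r<b$, because the $b$-closure of $\bar Y_j|_{B_j}$ is entirely clean.

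\begin{claim}
The invariant holds for $J'$ and $r+1$.
\end{claim}
\begin{proof}
Let $j\in J'$ be realized by $(L,t)$. For $i\in J'\setminus\{j\}$, define on $B_i$ the configurations $H_i=\bar Y_i$ and $D^i_\sigma=H_i\vee L_\sigma$.

The connected set $F_i$ contains $A_i$ and avoids $S_j$, so it is contaminated in $L_t$. As $Y_i$ is lightest, each of its searchers in $B_i$ lies in $S_i$ or has a clean neighbor. Such a searcher thus lies in $N[F_i]$ and is not clean in $L_t$. Hence $H_i\ge L_t$ on $B_i$, and $D^i_t=H_i$.

Say that $i$ \emph{fires} at time $\sigma$ if $D^i_\sigma$ is lightest in $[H_i,D^i_\sigma]$ and cleans a vertex of $S_i$. No index fires at time $t$. On the other hand, $i$ fires whenever $F_i$ is clean, because then every searcher of $D^i_\sigma$ is also a searcher of $H_i$. Let $\tau_1>t$ be the first time at which some index fires, and let $\tau\in[t,\tau_1-1]$ minimize $w(L_\tau)$. By Lemma~\ref{lem:linked}, $L_\tau$ is lightest in $[L_t,L_{\tau_1-1}]$.

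Let $t\le\sigma<\tau_1$. Every touched set $F_i$ with $i\ne j$ holds a searcher at time $\sigma$. So at most $3K+1$ of the sets $F_i$ with $i\in J'$ are touched. By item~4, no clean vertex of $N(B_i)$ has a neighbor in $F_i$. Consequently, for any configuration $D\ge H_i$ of $G[B_i]$, replacing $L_\sigma$ by $L_\sigma\wedge D$ on $B_i$ gives a configuration in $[L_t,L_\sigma]$. It is not lighter than $L_\tau$, which means that
\begin{equation}\label{eq:slack}
w(D\vee L_\sigma|_{B_i})-w(D)\le w(L_\sigma)-w(L_\tau),
\end{equation}
and the same holds for $f$.

For $\sigma=\tau$, inequality~\eqref{eq:slack} shows that $D^i_\tau$ is lightest in $[H_i,D^i_\tau]$. As $i$ does not fire at time $\tau$, no vertex of $S_i$ is clean in $L_\tau$.

Now let $i$ fire at time $\tau_1$, and suppose that $f(L_\tau)\ge K-r$. For $D=H_i$ we obtain $f(D^i_\sigma)\le f(H_i)+r$ for all $t\le\sigma<\tau_1$. The same bound holds for $\sigma=\tau_1$ since $i$ fires. By Lemma~\ref{lem:closure}, the $r$-closure of $H_i$ lies above $D^i_{\tau_1}$. Then $Y_i$ is $r$-retractable, a contradiction. Hence $f(L_\tau)\le K-r-1$.
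\end{proof}

We continue with $J'$. All rounds together delete $O(K^3dq^3)\le q^4/2$ indices, so Lemma~\ref{lem:separate} remains applicable. Therefore Claim~\ref{cl:false} applies in round $b$ at the latest.
\end{proof}

\subsection{Withdrawing Fronts}

\begin{lemma}\label{lem:fronts}
For a sufficiently large constant $c'$, among $c'K^{11}$ fronts $(A_j,Z_j)$ with disjoint $A_j$ one can find one that is not realized, within the bounds of Theorem~\ref{thm:prune}.
\end{lemma}
\begin{proof}
We show that the fronts line up along a corridor, choose one of them, and prove that it can be shifted to a lighter position.

\paragraph{Lining up the fronts.}
Each $Z_j$ has a clean vertex $x$ and a contaminated vertex $y$ in $N(A)$, since otherwise $\lambda_{Z_j}(A)=0$. Losing a factor of $K^3$, we may assume that $x$, $y$, and $\lambda=\lambda_{Z_j}(A)$ do not depend on $j$. Let $P_j$ be a lightest configuration that agrees with $Z_j$ outside $A_j$. Then $f_A(P_j)=\lambda$.

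An $x$--$y$ path with interior in $A$ meets every $A_j$. Number the fronts in the order of their first visit, and let $i<j$. Then $A_i$ is clean in $Z_j$. So the path visits $A_j$ after its last visit to $A_i$, and hence $A_j$ is contaminated in $Z_i$. On each component of $G[A]-A_i-A_j$, both $Z_i$ and $Z_j$ are constant. The component is adjacent to $A_i$ or to $A_j$, so it is clean in $Z_j$ or contaminated in $Z_i$. Thus, on $A$, each of $Z_i,P_i$ is at most each of $Z_j,P_j$.

For $v\in N(A)$, the properties of having a clean neighbor in $A$ and of having a contaminated neighbor in $A$ each change at most once along $P_1,P_2,\dots$. Losing a factor of $2K+1$, we pass to consecutive fronts $1,\dots,z$ along which none of them changes. From now on we restrict $P_j$ and $Z_j$ to $A$. Every $M\in[P_1,P_z]$ is compatible with the values that the first front has on $N(A)$. Therefore
\begin{equation}\label{eq:flow}
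f(M)\ge\lambda,\qquad\text{and hence}\qquad f(M\wedge P_j),\,f(M\vee P_j)\le f(M)\quad\text{for all } j.
\end{equation}

For $a<c$, the \emph{segment} $A[a,c]$ consists of $A_a$, $A_c$, and all vertices on which $P_a$ and $P_c$ differ. It is the union of $A_a$, $A_c$, and some components of $G[A]-A_a-A_c$, including all that are adjacent to both. So it is connected. Disjoint index intervals give disjoint segments, and $A[a,c]=A[a,i]\cup A[i,c]$ for $a<i<c$. An edge from the segment to the rest of $A$ either joins $A_a$ to a vertex that is clean in $P_a$, or joins $A_c$ to a vertex that is contaminated in $P_c$.

Suppose that $A_a$ is clean and $A_c$ is contaminated in $L_\sigma$. Let $L_\sigma^{a,c}$ equal $L_\sigma$ on the segment and $P_a$ on the rest of $A$. The description of the edges shows that this is a configuration in $[P_a,P_c]$. It also gives the following \emph{pasting rule}: if no clean vertex of $N(A)$ is adjacent to the segment, then we may replace $L_\sigma$ on the segment by any member of $[P_a,L_\sigma^{a,c}]$.

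\paragraph{Choosing a front.}
The segments $A[a,a+3]$ with $a=1,5,9,\dots$ are called \emph{windows}. For each, compute $\min(K+1,\peak(P_a,P_{a+3}))$. Let $\eta$ be the most frequent value, and call the windows that attain it \emph{standard}. Form \emph{tiles} $A[i_0,i_1],A[i_1,i_2],\dots$, each containing $5K$ standard windows. Only consecutive tiles intersect.

Let $m=4K^2+2K+2$. For each $v\in N(A)$, declare the first $m+1$ and the last $m+1$ tiles adjacent to $v$ \emph{critical}. There are $O(K^3)$ critical tiles among $\Omega(c'K^5)$. So we find $2m+3$ consecutive tiles that are not critical. Let $A[a_0,c_0]$ be their union, let $\Theta$ be the middle one, and let $A[a,a+3]$ be a standard window in $\Theta$. Write $\{j,j'\}=\{a+1,a+2\}$ so that $w(P_{j'})<w(P_j)$. We claim that front $j$ is not realized.

Suppose that $(L,t)$ realizes it, and write $Z=Z_j$. Define
\begin{align*}
p^-&=\min\{\peak(M,Z)\mid M\in[P_{a_0},Z],\ w(M)<w(Z)\},\\
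p^+&=\min\{\peak(Z,M)\mid M\in[Z,P_{c_0}],\ w(M)<w(Z)\}.
\end{align*}
At least one of them is finite, as $P_{j'}$ shows. All properties of our choice are invariant under time reversal, so we may assume that $p:=p^-\le p^+$.

\paragraph{Finding spare searchers.}
The tiles after $\Theta$ are contaminated at time $t$. Let $\tau_1$ be the first time at which more than $4K^2$ of them are clean. At that time at most $4K^2+2$ are clean and at most $2K$ hold a searcher, so at most $m$ are touched. This has two consequences. First, $A_c$ is still contaminated for some $j<c\le c_0$. Second, no vertex of $N(A)$ adjacent to $A[a_0,c_0]$ is clean, because such a vertex is adjacent to $m+1$ critical tiles after $\Theta$.

\begin{claim}
We have $\eta\le K$, and $f(L_{\tau_2})\le K-\eta+\lambda$ for some $\tau_2\in[t,\tau_1]$.
\end{claim}
\begin{proof}
Each of the at most $2K$ moves on $N(A)$ lies in the periods of at most $2K$ tiles. So some tile after $\Theta$ is clean at time $\tau_1$ and has no such move in its period. Its neighbors in $N(A)$ are occupied throughout this period.

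The periods of its $5K$ standard windows overlap at most $K$-fold, so five of them have no step in common pairwise. By the Erd\H{o}s--Szekeres theorem, three of these are cleaned in increasing or in decreasing order of their indices. Assume the former. In the latter case, argue with the chain $\bar P_z\le\dots\le\bar P_1$, which has the same segments and peaks.

Let $A[s,s+3]$ be the middle window, and let $a'$ and $c''$ be indices in the first and the third. During the period of the middle window, $A_{a'}$ is clean and $A_{c''}$ is contaminated. The configurations $(L_\sigma^{a',c''}\vee P_s)\wedge P_{s+3}$ form a strategy from $P_s$ to $P_{s+3}$. By~\eqref{eq:flow}, we have $f(L_\sigma^{a',c''})\ge\eta$ for some $\sigma$. Thus $\eta\le K$. Pasting $P_{a'}$ into $L_\sigma$ gives a member of $[L_t,L_\sigma]$ with at most $K-\eta+\lambda$ searchers. Now apply Lemma~\ref{lem:linked}.
\end{proof}

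As $\eta\le K$, there is a strategy $(M_s)$ of width $\eta$ from $P_a$ to $P_{a+3}$. Consider $(M_s\vee P_{j'})\wedge Z$ if $j'<j$, and $(M_s\wedge P_{j'})\vee Z$ otherwise. By~\eqref{eq:flow}, this shows that
\begin{equation}\label{eq:p}
p\le f(Z)+\eta-\lambda.
\end{equation}

\paragraph{Withdrawing.}
For $\sigma\in[t,\tau_1]$, let $I_\sigma=L_\sigma^{a_0,c}$, and let $o_\sigma=f(L_\sigma)-f(I_\sigma)$ count the searchers outside this segment. Note that $I_t=Z$. As long as $o_\sigma$ has stayed above $K-p$, the strategy $I_t,\dots,I_\sigma$ has width less than $p\le p^+$, and so $w(I_\sigma)\ge w(Z)$. This cannot last through time $\tau_2$, for then~\eqref{eq:p} would give $o_{\tau_2}\le K-\eta+\lambda-f(Z)\le K-p$.

So let $\tau\le\tau_2$ be the first time from $t$ on with $o_\tau\le K-p$. Either $\tau=t$ or $I_\tau=I_{\tau-1}$. Hence $f(I_\sigma)\le p$ and $w(I_\sigma)\ge w(Z)$ for all $\sigma\in[t,\tau]$.

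Let $M$ attain $p^-$. By Lemma~\ref{lem:commit}, we may assume that $M$ is lightest in $[M,Z]$. Paste $M$ into $L_\tau$ to obtain $C$. Going from $M$ to $Z$ and on to $I_\tau$ shows that $\peak(C,L_\tau)\le o_\tau+p\le K$. For $\sigma\in[t,\tau]$ we have
\[
w(L_\sigma\wedge C)-w(L_\sigma)=w(M)-w(I_\sigma)<0.
\]
Moreover, $L_t\wedge C$ is lightest in $[L_t\wedge C,L_t]$. So Lemma~\ref{lem:commit} gives $w(L_\sigma\wedge C)\le w(L_\sigma)$ for $\sigma<t$ as well. This contradicts Lemma~\ref{lem:delay}.
\end{proof}

This completes the proof of Theorem~\ref{thm:prune}.

\section{Computing the Pathwidth}

We need one more tie-break. The \emph{position} of a vertex is the sum of the numbers of the steps on it. An optimal strategy is \emph{canonical} if, among the optimal ones, its sequence of positions of $v_0,\dots,v_n$ is lexicographically smallest.

\begin{definition}[Prepared Region]
A region $A$ is \emph{prepared} if we know $h(A)$ and a set $\mathcal M(A)$ of at most $\nu d$ regions with the following property. Whenever $A$ is below a step $t$ of a canonical strategy $L$ of any instance and $(B,L_t|_{N[A]})$ is a candidate for $A$, we have $B\in\mathcal M(A)$.
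\end{definition}

\begin{lemma}\label{lem:lists}
The following lists can be computed in time $(Kd)^{O(K)}n^{O(1)}$.
\begin{enumerate}
\item[(a)] Let $B$ be a region such that all regions contained in it are prepared. Then we can compute a list that contains $L_t|_B$ for every canonical strategy $L$ of every instance and every step $t$ with $B$ below it.
\item[(b)] Consider an instance on $R$ such that all regions properly contained in $R$ are prepared, and let $i\ge0$. Then we can compute a list that contains $L_t|_{U_i}$ for every canonical strategy $L$ of this instance and every step $t$ on $v_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U=B$ in~(a) and $U=U_i$ in~(b). By~\eqref{eq:order} and Lemma~\ref{lem:regions}, $|N(U)|\le K$. We describe $L_t|_U$ by guesses with $(Kd)^{O(K)}$ outcomes in total. The algorithm tries all of them.

\paragraph{Guessing the searchers.}
In~(a), let $u_0$ be the top of $B$, and let $O=\{u_0\}$. In~(b), let $u_0$ be the top of $R$. Let $O$ consist of $u_0$ and the tops of all regions within $R$ that meet $S(X)\cup S(Y)\cup N(\{v_{i+1},\dots,v_n\})$. Then $|O|\le3Kd+1$. Consider a region within $A_{u_0}$ whose top is not in $O$. Both $X$ and $Y$ are constant on it, and it is contained in $U$ or disjoint from $U$. So if it contains a vertex of $S(L_t)\cap U$, it is below $t$.

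For regions $A\subseteq A_{u_0}$, let $\delta(A)=f_A(L_t)-\lambda_{L_t}(A)$. Children are pairwise non-adjacent and can be changed independently. Hence $\delta(A)$ is at least the sum of $\delta$ over the children of $A$. As $\delta\le K$, this inequality is strict for at most $K$ regions. Call a vertex of $A_{u_0}$ \emph{special} if it is occupied, is the top of one of these regions, or is the lowest common ancestor of two such vertices. There are at most $4K$ special vertices.

From the top down, we guess the special vertices outside $O$ that are ancestors of a vertex of $S(L_t)\cap U$. Let $u'$ be the next one. Guess its lowest proper ancestor $u$ that is special or in $O$, which is a vertex we already know. Let $A$ be the child of $A_u$ that contains $u'$. It is below $t$ and holds a searcher. So Lemma~\ref{lem:siblings}, applied to the active children of $A_u$, leaves $O(K^4)$ choices for $A$.

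All special vertices of $A$ lie in $A_{u'}$. Therefore $A$ and $A_{u'}$ have the same searchers and the same value of $\delta$. It follows that $A_{u'}=A$, or $(A_{u'},L_t|_{N[A]})$ is a candidate and $A_{u'}\in\mathcal M(A)$. Thus there are $(Kd)^{O(1)}$ choices for $u'$. Finally, guess $S(L_t)\cap U$ among $O$ and the guessed vertices.

\paragraph{Guessing the clean components.}
Let $W=(S(L_t)\cap U)\cup N(U)$. It remains to find the value of each component $D$ of $G[U]-W$. Guess the values on $N(U)$ at times $t-1$ and $t$. Also guess the values of the at most $2K+1$ components that contain $u_0$ or a vertex of $S(X)\cup S(Y)$.

Among the other components, those that are not active never change. Those with a neighbor that is unoccupied at time $t-1$ or $t$ have the value of that neighbor. Call the remaining ones \emph{loose}. A loose component $D$ is \emph{regular} if its period contains no move on $N(D)$.

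Let $x\in W$ be occupied at times $t-1$ and $t$. Let $\mu^-(x)$ and $\mu^+(x)$ be the minimum of $w(L_\sigma)$ over the times $\sigma<t$ and $\sigma\ge t$, respectively, at which $x$ is occupied. Guess the order of these at most $4K$ numbers, including ties. Then $\mu^\pm(D)=\max_{x\in N(D)}\mu^\pm(x)$ is the corresponding minimum over the times at which all of $N(D)$ is occupied.

\begin{claim}
A regular component $D$ is contaminated at time $t$ if, and only if, $\mu^+(D)\le\mu^-(D)$.
\end{claim}
\begin{proof}
Let $D$ be contaminated at time $t$. At any time $\sigma$ of its period, making $D$ contaminated again gives a member of $[L_t,L_\sigma]$. By Lemma~\ref{lem:linked}, the weight outside $D$ is therefore at least $\mu^+(D)$. If $\mu^-(D)<\mu^+(D)$, relocate $D$ to a time that attains $\mu^-(D)$, keeping the order of its moves. These moves become cheaper, a contradiction.

If $D$ is clean and $\mu^+(D)\le\mu^-(D)$, relocate it in the same way to a time that attains $\mu^+(D)$. No cost increases, no move outside $D$ happens later, and the move of step $t$ happens earlier. So $L$ was not canonical.
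\end{proof}

\begin{claim}
At most $4K+2$ loose components are irregular.
\end{claim}
\begin{proof}
By time reversal, it suffices to bound the contaminated ones by $2K+1$. Let $D$ be one of them, and let $e(D)$ be the last step on it. Choose $\tau\in[t,e(D)]$ such that $L_\tau$ is lightest in $[L_t,L_{e(D)}]$. At any time in $[t,e(D)]$, making $D$ clean gives a member of this interval. So the weight outside $D$ is always at least $w(L_\tau)$, and $D$ holds no searcher at time $\tau$. If $D$ were contaminated at time $\tau$, relocating it there would raise no cost and would make a move on $N(D)$ cheaper. Hence $\tau=e(D)$.

Sort these components by $e$. By what we have just shown, $f(L_{e(D)})$ does not increase along this order. Let $D'$ follow $D$. If $D'$ holds a searcher at time $e(D)$, then $f(L_{e(D')})<f(L_{e(D)})$. Otherwise the period of $D'$ lies after $e(D)$, so a vertex of $S(L_t)$ is cleaned between $e(D)$ and $e(D')$. Each case occurs at most $K$ times.
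\end{proof}

It remains to find a small pool that contains all irregular components. If a loose component $D$ is not a region, then $D\subsetneq A_u$ for some $u\in D$, and $A_u$ meets $W$. There are at most $2Kd$ such components. Next, suppose that $D$ has a neighbor $v_l\in W$ and contains a vertex of smaller index. Then $D$ meets $N(\{v_l,\dots,v_n\})$, so by~\eqref{eq:order} there are at most $2Kb$ such components. Every other irregular component is a region that is below a step of its period. By Lemma~\ref{lem:siblings}, it is among $O(K^4)$ selected loose regions. We guess the irregular components from this pool, together with their values.
\end{proof}

\begin{lemma}\label{lem:solve}
If all regions properly contained in $R$ are prepared, then every instance on $R$ can be solved in time $(Kd)^{O(K)}n^{O(1)}$.
\end{lemma}
\begin{proof}
Reject if $f(X)$ or $f(Y)$ exceeds $K$. Let $\mathcal L_i$ consist of the restrictions to $U_i$ of $X$, of $Y$, and of the lists that Lemma~\ref{lem:lists}(b) gives for $0,\dots,i$. For $i=n,\dots,0$ and each pair in $\mathcal L_i$, we store at most one strategy in $G[U_i]$ between the two configurations. For $i=n$ this is trivial.

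To pass from $i$ to $i-1$, try all ways of concatenating at most three stored strategies, with $v_i$ constant during each and a move on $v_i$ between consecutive ones. If $v_i\notin R$, we simply keep the table. For each pair in $\mathcal L_{i-1}$, store a valid result of least width. At the end, treat $v_0$ in the same way, and output a feasible result from $X$ to $Y$ in which the cost of $v_0$ is least.

For correctness, cut a canonical strategy at all steps on $v_0,\dots,v_i$, and restrict the pieces to $U_i$. Their ends lie in $\mathcal L_i$. We claim that the strategy stored for these ends is no wider than the piece. A piece for $i-1$ consists of at most three pieces for $i$, and by induction we may replace them by stored strategies. The result is valid, because a value of $v_i$ that is compatible with both ends of a strategy is compatible with everything in between. In the final step, this also preserves the configurations at which $v_0$ moves.
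\end{proof}

Note that Lemma~\ref{lem:solve} makes no recursive calls. It reads only the data stored with the regions, and these data serve all instances at once.

\begin{theorem}\label{thm:main}
Given an $n$-vertex graph $G$ and a number $k\ge2$, one can deterministically compute a path decomposition of width at most $k$, or conclude that $\pw(G)>k$, in time $2^{O(k\log k)}n^{O(1)}$. For $k<2$ the same algorithm runs in polynomial time.
\end{theorem}
\begin{proof}
We use iterative compression~\cite{RSV} and add the vertices one at a time. Keeping the new vertex occupied turns a strategy of width $k+1$ for the previous graph into a reference strategy with $b=k+2$. Compute the regions, and prepare them in order of increasing size. For a region $A$, proceed as follows.
\begin{enumerate}
\item Compute $h(A)\le b$ with Lemma~\ref{lem:solve}.
\item For every region $B\subsetneq A$, generate all candidates $(B,Z)$ for which $Z|_B$ is in the list of Lemma~\ref{lem:lists}(a).
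\item While the remaining candidates use $\nu$ pairwise disjoint regions, delete one candidate with Theorem~\ref{thm:prune}. The required instances are solved with Lemma~\ref{lem:solve}.
\item Let $\mathcal M(A)$ be the set of regions of the remaining candidates.
\end{enumerate}
In the second step, $Z$ is determined by its values on $B\cup N(B)\cup N(A)$, because every component of $G[A]-B$ meets $N(B)$ and holds no searcher. So there are $(Kd)^{O(K)}n^{O(1)}$ candidates. The third step never deletes a realized candidate. When it ends, fewer than $\nu$ of the remaining regions are inclusion-minimal, and thus $|\mathcal M(A)|\le\nu d$.

For each component $A$ of the graph, the first step also yields a strategy of width $h(A)$. We reject if some $h(A)$ exceeds $k+1$, and otherwise concatenate these strategies.

The total time is $(k\log n)^{O(k)}n^{O(1)}$. If $\log n\le k^2$, then $(\log n)^{O(k)}=2^{O(k\log k)}$. Otherwise $(\log n)^{O(k)}=n^{o(1)}$.
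\end{proof}

The \emph{cutwidth} of a hypergraph is the least $k$ for which the vertices can be ordered so that every gap is crossed by at most $k$ hyperedges.

\begin{corollary}\label{cor:others}
One can decide in time $2^{O(k\log k)}n^{O(1)}$, where $n$ is the input size, whether a graph has node search number or edge search number at most $k$, and whether a hypergraph has cutwidth at most $k$.
\end{corollary}
\begin{proof}
The node search number is $\pw(G)+1$~\cite{KP}. The edge search number is the pathwidth of the graph obtained by subdividing every edge twice~\cite{EST}.

Given a hypergraph, discard the hyperedges with fewer than two vertices. Replace each vertex $v$ by a clique $C_v$ of size $k+1$. Represent each hyperedge by a vertex adjacent to the cliques of all its members. We claim that $2k+1$ searchers suffice if, and only if, the cutwidth is at most $k$.

Given an ordering, handle each $v$ in turn: occupy $C_v$, clean the hyperedges that end at $v$, occupy those that start at $v$, and clean $C_v$. Conversely, consider a strategy of width $2k+1$. The times at which all of $C_v$ is occupied form a nonempty interval. These intervals are disjoint and thus define an ordering. Each hyperedge is occupied at some time in the interval of each of its members. Hence all hyperedges that cross the gap after $v$ are occupied at the end of the interval of $v$, and there are at most $k$ of them.
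\end{proof}

\section{Conclusion and Outlook}

We have shown that the quadratic exponent of typical sequences is not inherent to pathwidth. Dynamic programming over configurations of the search game runs in time $2^{O(k\log k)}n^{O(1)}$ once it is restricted to the places where well-organized searchers wait.

We have not reached a running time of $2^{O(k)}n^{O(1)}$. The remaining logarithm arises because Lemma~\ref{lem:lists} pays for each of its $O(k)$ choices separately, and removing it would require amortizing these choices against one another. We have also made no attempt to optimize the constants or the polynomial, and it is open whether the dependence on $n$ can be made linear. Finally, both parts of Theorem~\ref{thm:prune} use that the mirror of a configuration is again a configuration. This fails for digraphs, so directed pathwidth needs a different argument.

\begin{thebibliography}{99}\small
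\bibitem{BB} M.~Bannach and S.~Berndt. Positive-instance driven dynamic programming for graph searching. WADS 2019. arXiv:1905.01134.
\bibitem{BJT} H.~L. Bodlaender, L.~Jaffke, and J.~A. Telle. Typical sequences revisited: computing width parameters of graphs. STACS 2020. arXiv:1905.03643.
\bibitem{BK} H.~L. Bodlaender and T.~Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. \emph{J. Algorithms} 21, 1996.
\bibitem{DJPSY} E.~Dahlhaus, D.~S. Johnson, C.~H. Papadimitriou, P.~D. Seymour, and M.~Yannakakis. The complexity of multiterminal cuts. \emph{SIAM J. Comput.} 23, 1994.
\bibitem{DOR} D.~Dereniowski, D.~Osula, and P.~Rz\c{a}\.zewski. Finding small-width connected path decompositions in polynomial time. arXiv:1802.05501.
\bibitem{EST} J.~A. Ellis, I.~H. Sudborough, and J.~S. Turner. The vertex separation and search number of a graph. \emph{Inform. and Comput.} 113, 1994.
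\bibitem{Furer} M.~F\"urer. Faster computation of path-width. IWOCA 2016. arXiv:1606.06566.
\bibitem{GPRTW} A.~C. Giannopoulou, M.~Pilipczuk, J.-F. Raymond, D.~M. Thilikos, and M.~Wrochna. Cutwidth: obstructions and algorithmic aspects. \emph{Algorithmica} 81, 2019.
\bibitem{KP} L.~M. Kirousis and C.~H. Papadimitriou. Interval graphs and searching. \emph{Discrete Math.} 55, 1985.
\bibitem{KKKTT} K.~Kitsunai, Y.~Kobayashi, K.~Komuro, H.~Tamaki, and T.~Tano. Computing directed pathwidth in $O(1.89^n)$ time. \emph{Algorithmica} 75, 2016.
\bibitem{KL} T.~Korhonen and D.~Lokshtanov. An improved parameterized algorithm for treewidth. STOC 2023. arXiv:2211.07154.
\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67, 2020.
\bibitem{Lagergren} J.~Lagergren. Upper bounds on the size of obstructions and intertwines. \emph{J. Combin. Theory Ser. B} 73, 1998.
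\bibitem{Nagamochi} H.~Nagamochi. Linear layouts in submodular systems. ISAAC 2012.
\bibitem{Picard} J.-C. Picard. Maximal closure of a graph and applications to combinatorial problems. \emph{Management Sci.} 22, 1976.
\bibitem{RSV} B.~Reed, K.~Smith, and A.~Vetta. Finding odd cycle transversals. \emph{Oper. Res. Lett.} 32, 2004.
\bibitem{SV} K.~Suchan and Y.~Villanger. Computing pathwidth faster than $2^n$. IWPEC 2009.
\bibitem{Tamaki11} H.~Tamaki. A polynomial time algorithm for bounded directed pathwidth. WG 2011.
\bibitem{Tamaki17} H.~Tamaki. Positive-instance driven dynamic programming for treewidth. ESA 2017.
\bibitem{TSB} D.~M. Thilikos, M.~Serna, and H.~L. Bodlaender. Cutwidth I: a linear time fixed parameter algorithm. \emph{J. Algorithms} 56, 2005.
\bibitem{Thomas} R.~Thomas. A Menger-like property of tree-width: the finite case. \emph{J. Combin. Theory Ser. B} 48, 1990.
\end{thebibliography}

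\end{document}
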